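\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cL}{\mathscr L}
\newcommand{\cN}{\mathscr N}
\newcommand{\cO}{\mathscr O}
\newcommand{\cS}{\mathscr S}
\newcommand{\cU}{\mathscr U}
\newcommand{\gc}{\mathfrak c}
\newcommand{\gp}{\mathfrak p}
\newcommand{\Kum}{\mathsf{Kum}}
\newcommand{\bw}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\ov}{\overline}
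\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}

\title[Commuting trivectors and HK fourfolds of Kummer type]{Commuting trivectors and a Mukai model for\\ HK fourfolds of Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\omega_1$ be a general alternating $3$-form on $\CC^9$, and let $\omega_2$ be general among the $3$-forms with $\omega_1\wedge\omega_2=0$. We prove that the $5$-dimensional subspaces on which both forms vanish are parametrized by a hyperk\"ahler (HK) fourfold of Kummer type, on which the Pl\"ucker class has square $10$ and divisibility $2$. The general polarized fourfold with these invariants arises in this way, and the tautological quotient bundle restricts to O'Grady's rigid stable bundle of rank $4$. This is the explicit locally complete family predicted by O'Grady. Its moduli space is birational to $\Gr(2,4)/\PSp_4(\FF_3)$, and hence unirational.
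\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Mukai \cite{Muk} described the general $K3$ surface of small genus as a zero locus in a Grassmannian, embedded by the sections of a rigid vector bundle. In dimension $4$, the families of Beauville--Donagi \cite{BD} and Debarre--Voisin \cite{DV} have the same shape. Both parametrize HK fourfolds of type $K3^{[2]}$.

O'Grady \cite{OG} constructed rigid stable bundles of rank $4$ on general polarized HK fourfolds of Kummer type, with the aim of finding such a model in the other known deformation class. He predicted in \cite[\S1.1]{OG} that the bundle would lead to an explicit description of the general fourfold with a polarization of square $10$ and divisibility $2$. The present paper gives that description.

Two other constructions of locally complete families of Kummer type are relevant. Giovenzana, Rojas and Song \cite{GRS} recently described a projective model of the general fourfold of square $2$ and divisibility $2$. Bayer, Perry, Pertusi and Zhao have announced a construction by moduli of objects on noncommutative abelian surfaces; see \cite{Per}. As far as we know, the family below is the first locally complete family of Kummer type given by zero loci of sections of a homogeneous bundle on a Grassmannian.

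The relation between a \emph{single} trivector in nine variables and a curve of genus $2$ is well studied; see Gruson--Sam--Weyman \cite{GSW} and Rains--Sam \cite{RS}. Benedetti, Manivel and Tanturri \cite{BMT} recover from the trivector the generalized Kummer fourfold of the Jacobian. Those fourfolds have three moduli. The fourth modulus will come from a second trivector.

\subsection{Main result}
Let $V$ be a complex vector space of dimension $9$, and let
\[
0\longrightarrow\cU\longrightarrow V\otimes\cO\longrightarrow\cF\longrightarrow0
\]
be the tautological sequence on $\Gr(5,V)$. A \emph{pencil} is a $2$-dimensional subspace $P\subset\bw3V^\vee$. It is \emph{commuting} if $\omega\wedge\omega'=0$ for all $\omega,\omega'\in P$. We let
\begin{equation}\label{eq:XP}
X_P:=\{U\in\Gr(5,V)\mid \omega_{|U}=0\text{ for all }\omega\in P\}
\end{equation}
be the zero scheme of the corresponding section of $P^\vee\otimes\bw3\cU^\vee$. This bundle has rank $20=\dim\Gr(5,V)$, so $X_P$ is finite for a general pencil. For commuting pencils it is not.

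Choose a basis $x_1,\dots,x_9$ of $V^\vee$, and write $[ijk]=x_i\wedge x_j\wedge x_k$. Let $\gc\subset\bw3V^\vee$ be the span of
\begin{equation}\label{eq:cartan}
\begin{aligned}
&[123]+[456]+[789], &\qquad& [147]+[258]+[369],\\
&[159]+[267]+[348], &\qquad& [168]+[249]+[357].
\end{aligned}
\end{equation}
This is the Cartan subspace of Vinberg and Elashvili \cite{VE}. Every pencil in $\gc$ is commuting, and $\PSp_4(\FF_3)$ acts on $\Gr(2,\gc)$; see Section~\ref{ss:heis}.

Let $\Kum^2_{10}$ be the moduli space of polarized HK fourfolds $(M,h)$ of Kummer type such that $h$ has Beauville--Bogomolov--Fujiki square $q(h)=10$ and divisibility $2$. It is irreducible of dimension $4$; see \cite[\S1.2]{OG}.

\begin{thm}\label{thm:main}
Let $P$ be a general point of $\Gr(2,\gc)$.
\begin{enumerate}
\item The scheme $X_P$ is a HK fourfold of Kummer type. The Pl\"ucker class $h$ has square $10$ and divisibility $2$.
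\item The restriction of $\cF$ to $X_P$ is O'Grady's bundle, i.e., the unique slope stable bundle of rank $4$ with $c_1(\cF)=h$ and $8c_2(\cF)-3h^2=c_2(X_P)$. Its space of global sections is $V$.
\item The assignment $P\mapsto(X_P,h)$ induces a birational map
\[
\Gr(2,\gc)/\PSp_4(\FF_3)\dashrightarrow\Kum^2_{10}.
\]
\end{enumerate}
\end{thm}

\begin{crl}\label{crl:main}
The moduli space $\Kum^2_{10}$ is unirational, and the fourfolds defined over $\QQ$ are Zariski dense in it. For general $[(M,h)]\in\Kum^2_{10}$, the polarization is very ample, O'Grady's bundle $\cF$ is globally generated, and
\begin{equation}\label{eq:chow}
8c_2(\cF)-3c_1(\cF)^2=c_2(M)\quad\text{in }\CH^2(M).
\end{equation}
\end{crl}

O'Grady proved \eqref{eq:chow} in cohomology, and proposed its validity in the rational Chow group as a test of the generalized Franchetta conjecture \cite[Remark~1.4]{OG}. For square $10$ it holds even with integer coefficients.

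\begin{rmk}
The wedge product of trivectors is the Lie bracket in degree $1$ of the $\ZZ/3$-graded Lie algebra $\mathfrak e_8=\mathfrak{sl}(V)\oplus\bw3V^\vee\oplus\bw6V^\vee$, whence the word ``commuting''. By \cite{VE}, a general trivector is $\SL(V)$-conjugate to an element $\omega\in\gc$, and the trivectors commuting with a general $\omega\in\gc$ are exactly the elements of $\gc$. Thus Theorem~\ref{thm:main} gives the coordinate-free statement in the abstract. We do not determine precisely which commuting pencils give a smooth $X_P$.
\end{rmk}

\subsection{Outline of the proof}
Contracting the identity $\omega_1\wedge\omega_2=0$ gives four relations among the twenty equations of $X_P$. So $X_P$ is locally defined by sixteen equations, and a determinant computation shows that its expected canonical bundle is trivial. Since the section defining $X_P$ is far from general, Bertini's theorem gives no information on smoothness.

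We therefore start from a special pencil $P_0$, written in terms of theta functions on the Jacobian $B$ of a genus $2$ curve. Let $f\colon B\to A$ be an isogeny of degree $2$, and embed $B$ in $\PP^8$ by $|3\Theta|$. For general $Z\in K_2(A)$, the six points of $f^{-1}(Z)$ span a $\PP^4$ which is isotropic for $P_0$. This identifies $K_2(A)$ birationally with a component of $X_{P_0}$. By comparing volume forms we show that it is a smooth connected component, and hence it deforms with the pencil.

To exclude further components, we count the subspaces $U\in X_P$ containing a given vector. Linear algebra shows that there is room for only nine, and the component already found supplies $c_4(\cF)=9$ of them. Finally, the rigidity and uniqueness of O'Grady's bundle allow us to recover $P$ from $(X_P,h)$.

\subsection{Organization of the paper}
Section~\ref{sec:prel} contains the background that we need. Section~\ref{sec:local} treats the local structure of $X_P$, Section~\ref{sec:special} the special pencil, and Section~\ref{sec:general} the general pencil. The proofs of Theorem~\ref{thm:main} and Corollary~\ref{crl:main} are completed in Section~\ref{sec:proof}.

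\subsection{Conventions}
We work over $\CC$, and $\PP(V)$ is the space of lines in $V$. A subspace is \emph{isotropic} for a form, or for a pencil, if the forms in question restrict to zero on it. Contraction with a vector $v$ is denoted by $\iota_v$. Restrictions of $\cU$ and $\cF$ to subschemes are denoted by the same letters.

\section{Preliminaries}\label{sec:prel}

\subsection{The Heisenberg group}\label{ss:heis}
Index the basis of $V^\vee$ by $u=(i,j)\in\FF_3^2$, with $x_u=x_{3i+j+1}$ for $0\le i,j\le2$. Let $\zeta$ be a primitive cube root of unity. The Heisenberg group $H\subset\SL(V)$ is generated by the maps $x_u\mapsto x_{u+v}$ and $x_u\mapsto\zeta^{\lambda(u)}x_u$, where $v\in\FF_3^2$ and $\lambda$ is a linear form. It acts irreducibly on $V$. Its image $\ov H\subset\PGL(V)$ is isomorphic to $\FF_3^4$ and acts on $\bw3V^\vee$.

The four trivectors in \eqref{eq:cartan} are sums over the four classes of parallel lines in $\FF_3^2$, and they are $H$-invariant. Their wedge products vanish because nonparallel lines meet.

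\begin{lmm}\label{lmm:eigen}
The space of $\ov H$-invariants in $\bw3V^\vee$ is $\gc$. Every other character of $\ov H$ occurs with multiplicity $1$.
\end{lmm}
\begin{proof}
A noncentral element of $H$ has eigenvalues $1,\zeta,\zeta^2$, each three times. Its trace on $\bw3V^\vee$ is the coefficient of $t^3$ in $(1+t^3)^3$, which is $3$. Since $84=81+3$, the representation is the sum of the regular one and three trivial ones.
\end{proof}

Let $N$ be the normalizer of $\ov H$ in $\PGL(V)$. It is classical that $N/\ov H\cong\Sp_4(\FF_3)$. The group $N$ permutes the eigenspaces of $\ov H$, so it preserves $\PP(\gc)$. The involution $x_u\mapsto x_{-u}$ acts on $\gc$ as $-1$. Hence $N$ acts on $\Gr(2,\gc)$ through $\PSp_4(\FF_3)$. We also use the fact that $\SL(V)\cdot\gc$ is dense in $\bw3V^\vee$; see \cite{VE}.

\subsection{Fourfolds of Kummer type}\label{ss:kummer}
Let $M$ be a HK fourfold of Kummer type. Its odd Chern classes vanish in rational cohomology, its Euler characteristic is $108$, and for $\alpha\in H^2(M)$ we have
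\begin{equation}\label{eq:numbers}
\int_M\alpha^4=9q(\alpha)^2,\qquad \int_Mc_2(M)\alpha^2=54q(\alpha),\qquad \int_Mc_2(M)^2=756;
\end{equation}
see \cite{HT} and \cite[\S2.2]{OG}. The group $\Aut^0(M)$ of automorphisms acting trivially on $H^2(M)$ has order $2\cdot81$. For the generalized Kummer fourfold $K_2(A)$ it contains the translations by $A[3]$; see \cite{BNS,HT}.

We have $H^2(K_2(A);\ZZ)=\mu_A(H^2(A;\ZZ))\oplus\ZZ\delta$. The sum is orthogonal, $\mu_A$ is an isometric embedding, $q(\delta)=-6$, and $2\delta$ is the class of the Hilbert--Chow divisor. Every wall of the ample cone inside the positive cone is orthogonal to a divisor class of square $-6$; see \cite{Yos} and \cite[Proposition~8.2]{OG}. Recall also that $q(D,D')\ge0$ for effective divisors with no common component, and that a nonzero effective divisor pairs positively with every ample class.

\begin{lmm}\label{lmm:ample}
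Let $A$ be an abelian surface with $\NS(A)=\ZZ\ell$, where $\ell$ is ample and $\ell^2=4$. Put $\mu=\mu_A(\ell)$ and $h_0=2\mu-\delta$. Then $h_0$ is ample, of square $10$ and divisibility $2$. A linear subsystem of $|h_0|$ of positive dimension has no fixed divisor.
\end{lmm}
\begin{proof}
The square and the divisibility are clear. The class $\mu-t\delta$ is ample for small $t>0$. Suppose that it is orthogonal to an integral class $x\mu-y\delta$ of square $-6$. Then $4x=6yt$ and $4x^2-6y^2=-6$, so $t^2=\frac23(1-y^{-2})$. Thus $t=0$ or $t^2\ge1/2$. It follows that $\mu-t\delta$ is ample for $0<t<1/\sqrt2$. In particular $h_0$ and $3\mu-2\delta$ are ample.

Let $D$ be the fixed part of the subsystem, and let $x\mu-y\delta\neq0$ be the class of the moving part. Pairing both parts with the nef class $\mu$ gives $0\le x\le2$. Pairing the moving part with $\delta$ and with itself gives $y\ge0$ and $4x^2\ge6y^2$. Hence the class of $D$ is $0$, $-\delta$ or $\mu-\delta$. None of these pairs positively with $3\mu-2\delta$, so $D=0$.
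\end{proof}

\subsection{O'Grady's bundles}
Let $(B,\Theta)$ be a principally polarized abelian surface, and let $f\colon B\to A$ be an isogeny of degree $2$. It induces a rational map $\rho\colon K_2(B)\dashrightarrow K_2(A)$ of degree $4$. Let $\nu\colon Y\to K_2(B)$ be the blow-up of the indeterminacy locus, and let $\tilde\rho\colon Y\to K_2(A)$ be the resulting morphism \cite[Proposition~3.1]{OG}. Let $\cL$ be the line bundle on $K_2(B)$ of class $\mu_B(\Theta)$, and put
\begin{equation}\label{eq:E}
\cE:=\tilde\rho_*\nu^*\cL .
\end{equation}

\begin{thm}[O'Grady]\label{thm:OG}\leavevmode
\begin{enumerate}
\item The sheaf $\cE$ is locally free of rank $4$, with $c_1(\cE)=2\mu_A(f_*\Theta)-\delta$. All the cohomology of its bundle of traceless endomorphisms vanishes.
\item For general $[(M,h)]\in\Kum^2_{10}$ there is, up to isomorphism, exactly one slope stable bundle of rank $4$ on $M$ with $c_1=h$ and $8c_2-3c_1^2=c_2(M)$ in cohomology.
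\end{enumerate}
\end{thm}

Item (1) is \cite[Theorem~3.2, \S3.4 and Corollary~5.4]{OG}, and item (2) is \cite[Theorem~1.1]{OG} for $e=10$. Since $\cL$ is nef and big with $q(\cL)=2$, Riemann--Roch and the Kawamata--Viehweg theorem give
\begin{equation}\label{eq:nine}
h^0(\cE)=h^0(\cL)=3\tbinom32=9 .
\end{equation}

\section{Isotropic subspaces of a commuting pencil}\label{sec:local}

\subsection{Set-up}
Throughout this section $P=\langle\omega_1,\omega_2\rangle$ is a commuting pencil, and we assume that
\begin{equation}\label{eq:no6}
\text{no $6$-dimensional subspace of $V$ is isotropic for $P$.}
\end{equation}
This is an open condition on $P$. Let $s=(\omega_{1|\cU},\omega_{2|\cU})$ be the section of $(\bw3\cU^\vee)^{\oplus2}$ defining $X_P$. Let $X_P^\circ\subset X_P$ be the open subset where $X_P$ is smooth of dimension $4$.

\subsection{Four relations among the equations}

\begin{prp}\label{prp:local}\leavevmode
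\begin{enumerate}
\item Near each of its points, $X_P\subset\Gr(5,V)$ is defined by $16$ equations $g_1,\dots,g_{16}$. The same holds for a family of such pencils.
\item On $X^\circ_P$ there is an exact sequence
\begin{equation}\label{eq:tangent}
0\longrightarrow T_{X_P^\circ}\longrightarrow\cU^\vee\otimes\cF\longrightarrow(\bw3\cU^\vee)^{\oplus2}\longrightarrow\cF^\vee(1)\longrightarrow0 .
\end{equation}
\item There is a nowhere vanishing $4$-form $\Omega$ on $X^\circ_P$ with the following property. Near every point of $X_P$, smooth or not, $\Omega$ is the Poincar\'e residue of $\tau/(g_1\cdots g_{16})$ for a local generator $\tau$ of $\omega_{\Gr(5,V)}$.
\end{enumerate}
\end{prp}
\begin{proof}
For $v\in V$ define $\partial_v\colon(\bw3\cU^\vee)^{\oplus2}\to\bw5\cU^\vee=\cO(1)$ by
\[
\partial_v(\eta_1,\eta_2)=(\iota_v\omega_1)_{|\cU}\wedge\eta_2-(\iota_v\omega_2)_{|\cU}\wedge\eta_1 .
\]
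Then $\partial_v(s)=\iota_v(\omega_1\wedge\omega_2)_{|\cU}=0$ on the whole Grassmannian. On the scheme $X_P$, the map $\partial_v$ vanishes when $v$ is a local section of $\cU$. So the $\partial_v$ combine to a map
\[
\partial\colon(\bw3\cU^\vee)^{\oplus2}_{|X_P}\longrightarrow\cF^\vee(1)_{|X_P}.
\]
If $\partial$ is not surjective at $U$, there is a $v\notin U$ with $(\iota_v\omega_i)_{|U}=0$ for $i=1,2$. Then $U+\CC v$ is isotropic, contradicting \eqref{eq:no6}. Thus $\partial$ is surjective, and $\cN:=\ker\partial$ is a vector bundle of rank $16$ on $X_P$.

Given $U\in X_P$, choose $v_1,\dots,v_4$ spanning a complement of $U$. The common kernel of the $\partial_{v_j}$ is a vector bundle of rank $16$ on a neighborhood of $U$ in $\Gr(5,V)$. It restricts to $\cN$, and $s$ is a section of it. The components $g_1,\dots,g_{16}$ of $s$ in a local frame give item (1), also when $P$ varies. On $X_P^\circ$ the bundle $\cN$ is the normal bundle, and this gives item (2).

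Since $\det\bw3\cU^\vee=\cO(6)$ and $\det\cF^\vee(1)=\cO(3)$, we have $\det\cN=\cO_{X_P}(9)$. As $\omega_{\Gr(5,V)}=\cO(-9)$, the line bundle $\omega_{\Gr(5,V)}\otimes\det\cN$ is trivial on all of $X_P$. A trivialization gives item (3).
\end{proof}

\subsection{Components which carry a volume form}
The next result makes no assumption on the dimensions of the other components of $X_P$.

\begin{prp}\label{prp:component}
Let $W$ be an irreducible component of $X_P$ which meets $X^\circ_P$. Suppose that a resolution of $W$ has a nonzero regular $4$-form. Then this form is a constant multiple of $\Omega$. Moreover $W$ is a connected component of $X_P$, the scheme $X_P$ is normal along $W$, and $\Omega$ generates $\omega_W$.
\end{prp}
\begin{proof}
Let $W'\to W$ be the normalization. Let $D\subset W'$ be a prime divisor, and let $y\in W$ be the image of its generic point. We claim that
\begin{equation}\label{eq:order}
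\ord_D\Omega\le0,\quad\text{with equality only if }y\in X^\circ_P .
\end{equation}

Let $R=\cO_{\Gr(5,V),y}$, a regular local ring of dimension $17$, and let $\gp\subset R$ be the prime ideal of $W$. The equations $g_1,\dots,g_{16}$ generate $\gp R_\gp$. Since $\gp^2$ has height $16$, prime avoidance for cosets \cite[Theorem~124]{Kap} allows us to choose successively $g_i'\in g_i+\gp^2$ forming a regular sequence. Then $S:=R/(g'_1,\dots,g'_{16})$ is a $1$-dimensional complete intersection with $S_\gp=\CC(W)$. Because $g_i'\equiv g_i\pmod{\gp^2}$, its dualizing module has a generator which equals $\Omega$ at $\gp$.

Let $S'$ be the normalization of $S/\gp S$. Duality for the finite homomorphism $S\to S'$ gives $\omega_{S'}=J\cdot\Omega$, where
\[
J=\{\psi(1)\bmod\gp\mid\psi\in\Hom_S(S',S)\}.
\]
This is an ideal of $S'$ contained in $S/\gp S$. Hence $\ord_D\Omega\le0$. If equality holds, some $\psi(1)$ is a unit at $D$, and therefore a unit of the local ring $S$. Since $\gp\cdot\psi(1)=0$, we get $\gp S=0$, and then $S'=J\subset S$. So $S$ is regular, and the $g_i'$ are part of a regular system of parameters of $R$. The same is then true of the $g_i$, i.e., $y\in X^\circ_P$. This proves \eqref{eq:order}.

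Let $\Omega'$ be the given regular form. By \eqref{eq:order}, the function $\Omega'/\Omega$ has no poles on the normal projective variety $W'$, so it is constant. It follows that $\ord_D\Omega=0$ for every $D$, and hence $\dim(W\setminus X^\circ_P)\le2$.

By Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}, the germ defined by $16$ equations in a smooth germ of dimension $20$ cannot be disconnected by removing a closed subset of dimension at most $2$. So no other component of $X_P$ meets $W$. Along $W$, the scheme $X_P$ is now a local complete intersection which is regular in codimension $1$. It is therefore normal, and $\Omega$ generates its dualizing sheaf.
\end{proof}

\section{A special pencil}\label{sec:special}

\subsection{Statement of the main result}
Let $C$ be a very general curve of genus $2$, with Weierstrass points $w_1,\dots,w_6$, and let $B=\Pic^0(C)$. The curves
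\[
\Theta_k=\{p-w_k\mid p\in C\}\subset B
\]
are distinct smooth symmetric theta divisors through $0$. Let $\vartheta_k$ be a section with divisor $\Theta_k$. Put $\Theta=\Theta_1$ and $\varepsilon=w_2-w_1\in B[2]$. Then
\begin{equation}\label{eq:eps}
\Theta_2=\Theta+\varepsilon,\qquad \Theta_1\cap\Theta_2=\{0,\varepsilon\},\qquad \varepsilon\notin\Theta_k\text{ for }k\ge3 .
\end{equation}
Let $f\colon B\to A:=B/\langle\varepsilon\rangle$ be the quotient map. The class $f_*\Theta$ has square $4$ and generates $\NS(A)$. So Lemma~\ref{lmm:ample} applies, with $h_0=c_1(\cE)$.

Let $L=\cO_B(3\Theta)$. We identify $V^\vee$ with $H^0(B,L)$ by means of a theta structure, so that $B\subset\PP(V)$ and $B[3]$ acts as $\ov H$; see \cite[Chapter~6]{BL}. Trivectors become alternating sections of $L^{\boxtimes3}$ on $B^3$. Consider
\begin{equation}\label{eq:omegak}
\omega_k(x,y,z):=\vartheta_1(x+y+z)\,\vartheta_k(x-y)\,\vartheta_k(y-z)\,\vartheta_k(z-x),\qquad 1\le k\le6 .
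\end{equation}

\begin{prp}\label{prp:special}
The pencil $P_0:=\langle\omega_1,\omega_2\rangle$ belongs to $\Gr(2,\gc)$ and satisfies \eqref{eq:no6}. Moreover:
\begin{enumerate}
\item The rule $Z\mapsto\langle f^{-1}(Z)\rangle$, for general $Z$, extends to an isomorphism $\kappa$ from $K_2(A)$ onto a connected component $W_0$ of the scheme $X_{P_0}$. The group $\ov H$ acts on $W_0$ as the group of translations $A[3]$.
\item We have $\kappa^*\cF\cong\cE$ and $H^0(W_0,\cF)=V$.
\item An element of $\gc$ which vanishes on every $U\in W_0$ belongs to $P_0$.
\end{enumerate}
\end{prp}

\subsection{The trivectors $\omega_k$}

\begin{lmm}\label{lmm:inc}
Each $\omega_k$ belongs to $\gc$.
\end{lmm}
\begin{proof}
The divisor of $\omega_k$ is invariant under permutations of the three factors. For fixed $y,z$, its class on the first factor is that of $(\Theta-y-z)+(\Theta_k+y)+(\Theta_k+z)$. This is linearly equivalent to $3\Theta$ by the theorem of the square. By symmetry and the seesaw principle, $\omega_k$ is a section of $L^{\boxtimes3}$, and it is either symmetric or alternating. It vanishes to order exactly $1$ along $\{x=y\}$, so it is alternating.

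The divisor is also invariant under the diagonal action of $B[3]$. Hence $\omega_k$ is an eigenvector of $\ov H$. The rational functions $\omega_k/\omega_1$ are invariant under all diagonal translations, since they have no zeros or poles on a general orbit. So all the $\omega_k$ belong to the same eigenspace. They are not proportional, and by Lemma~\ref{lmm:eigen} that eigenspace is $\gc$.
\end{proof}

\begin{lmm}\label{lmm:stable}
No $6$-dimensional subspace of $V$ is isotropic for $\omega_1$.
\end{lmm}
\begin{proof}
We show that $\omega_1$ is $\SL(V)$-stable. Its orbit is closed: otherwise its stabilizer would lie in a proper parabolic subgroup by \cite[Corollary~3.5]{Kem}, whereas it contains the irreducible group $H$.

The Lie algebra of the stabilizer is invariant under conjugation by $H$. Now $\mathfrak{sl}(V)$ is the direct sum of the $80$ lines spanned by lifts $g_t\in H$ of the nonzero elements $t\in B[3]$, and these lines have distinct characters. So if the stabilizer is infinite, some $g_t$, acting as a derivation, kills $\omega_1$. This gives a relation among three sections whose divisors are those of
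\[
\omega_1(x+t,y,z),\qquad\omega_1(x,y+t,z),\qquad\omega_1(x,y,z+t).
\]
The first two vanish on the irreducible variety $\{y-z\in\Theta,\ z-x\in\Theta\}\cong B\times\Theta\times\Theta$. The third does not, because $x+y+z$ and $x-y$ both map this variety onto $B$, and $\Theta\pm t\ne\Theta$. This contradiction proves stability.

Suppose that a $6$-dimensional subspace is isotropic. Choose a basis of $V^\vee$ whose first three elements vanish on it, and give the basis the weights $(2,2,2,-1,\dots,-1)$. Every monomial of $\omega_1$ then has nonnegative weight. This contradicts the Hilbert--Mumford criterion.
\end{proof}

\subsection{Six points spanning a $\PP^4$}
For $a\in B$ put $a'=a+\varepsilon$, and let $\theta_a$ be a section with divisor $\Theta+a$. By \eqref{eq:eps}, the common zeros of $\theta_a$ and $\theta_{a'}$ are $a$ and $a'$.

Let $(a,b,c)$ be a general triple with $a+b+c=0$. Then $Z=\{f(a),f(b),f(c)\}$ is a general point of $K_2(A)$, and
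\[
\Sigma:=f^{-1}(Z)=\{a,a',b,b',c,c'\}.
\]
We may assume that
\begin{equation}\label{eq:generic}
\text{no three of the six curves $\Theta+x$, for $x\in\Sigma$, have a common point.}
\end{equation}
This is clear when two of the three curves have the same letter. For three different letters, the triples with a common point are parametrized by a finite cover of $\Theta^3$, while all triples form a variety of dimension $4$. Consider the following sections of $L$:
\begin{equation}\label{eq:sj}
s_0=\theta_a\theta_b\theta_c,\qquad s_1=\theta_a\theta_{b'}\theta_{c'},\qquad s_2=\theta_{a'}\theta_b\theta_{c'},\qquad s_3=\theta_{a'}\theta_{b'}\theta_c .
\end{equation}
Let $U\subset V$ be the linear span of $\Sigma$.

\begin{lmm}\label{lmm:span}
The sections $s_0,\dots,s_3$ form a basis of the annihilator of $U$. In particular $\dim U=5$. Moreover $B\cap\PP(U)=\Sigma$, and $U\in X_{P_0}$.
\end{lmm}
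\begin{proof}
By \eqref{eq:generic}, at a point of $(\Theta+a)\cap(\Theta+b)$ the section $s_3$ is the only $s_j$ that does not vanish. The same holds for each $s_j$ and a suitable pair of curves, so the $s_j$ are linearly independent. It also follows that a common zero of the $s_j$ lies on two curves with the same letter. So their common zero set is $\Sigma$.

Next we show that $\Sigma$ imposes at least five conditions on $H^0(L)$. The points $a,a'$ impose two. The linear system $|(\Theta+b)+(\Theta+c)|$ is a translate of $|2\Theta|$. It has no base points, and it identifies two distinct points exactly when their sum is $b+c$. So it has a member passing through $b',c'$ and not through $b,c$. Multiplying by $\theta_a$, we get a section of $L$ whose restriction to $\Sigma$ has support $\{b,c\}$. In the same way, $\theta_{a'}$ and $|(\Theta+b)+(\Theta+c')|$ give sections with supports $\{b,c'\}$ and $\{b',c\}$. These three restrictions are linearly independent and vanish at $a,a'$. Thus $\dim U\ge5$, and the $s_j$ are a basis of the annihilator.

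Lastly, take three distinct points $x,y,z\in\Sigma$. If two of them differ by $\varepsilon$, then $\omega_1$ and $\omega_2$ vanish at $(x,y,z)$ because $\varepsilon\in\Theta_1\cap\Theta_2$. Otherwise $x+y+z\in\{0,\varepsilon\}$, and the factor $\vartheta_1(x+y+z)$ vanishes. So $U$ is isotropic.
\end{proof}

\begin{lmm}\label{lmm:tangent}
The tangent space to $X_{P_0}$ at $U$ has dimension at most $4$.
\end{lmm}
\begin{proof}
Represent the points of $\Sigma$ by vectors of $V$, denoted by the same letters. A tangent vector is a linear map $\varphi\colon U\to V/U$ such that
\begin{equation}\label{eq:linear}
\omega_i(\varphi x,y,z)+\omega_i(x,\varphi y,z)+\omega_i(x,y,\varphi z)=0
\end{equation}
for $i=1,2$ and $x,y,z\in\Sigma$. It is determined by the $24$ numbers $\varphi_j(x):=s_j(\varphi x)$.

If $z=y'$, the linear form $\omega_i(\,\cdot\,,y,z)$ is zero. If $y$ and $z$ have different letters, then \eqref{eq:omegak} and \eqref{eq:generic} show that it is a nonzero multiple of
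\[
\theta_{-y-z}\,\theta_y\,\theta_z\quad(i=1),\qquad\qquad\theta_{-y-z}\,\theta_{y'}\,\theta_{z'}\quad(i=2).
\]
Each of these is one of the $s_j$. Write $\alpha\sim\beta$ for a linear relation between $\alpha$ and $\beta$ with both coefficients nonzero. Then \eqref{eq:linear} gives the following relations.
\[
\begin{array}{c|c|c}
(x,y,z)& i=1& i=2\\ \hline
(a,a',b)&\varphi_2(a)\sim\varphi_0(a')&\varphi_1(a)\sim\varphi_3(a')\\
(a,a',b')&\varphi_3(a)\sim\varphi_1(a')&\varphi_0(a)\sim\varphi_2(a')\\
(a,a',c)&\varphi_3(a)\sim\varphi_0(a')&\varphi_1(a)\sim\varphi_2(a')
\end{array}
\]
Consider the eight numbers $\varphi_j(x)$ with $x\in\{a,a'\}$. By the last column, the four for which $\theta_x$ divides $s_j$ are fixed nonzero multiples of one parameter $m_a$. By the middle column, the other four are fixed nonzero multiples of one parameter $n_a$. By symmetry we have parameters $m_b,n_b,m_c,n_c$ as well, and these six numbers determine $\varphi$.

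Now take $i=1$. The triple $(a,b,c)$ gives a relation with nonzero coefficients among $\varphi_0(a)$, $\varphi_0(b)$, $\varphi_0(c)$, i.e., among $m_a,m_b,m_c$. The triple $(a',b,c)$ gives one among $\varphi_0(a')$, $\varphi_3(b)$, $\varphi_2(c)$, i.e., among $n_a,n_b,n_c$. At most four parameters remain.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:special}}
The first sentence follows from Lemmas~\ref{lmm:inc} and~\ref{lmm:stable}. By Lemma~\ref{lmm:span}, we have a generically injective rational map $\kappa\colon K_2(A)\dashrightarrow X_{P_0}$. It is equivariant for $B[3]\cong A[3]$. By Lemma~\ref{lmm:tangent}, the closure $W_0$ of its image is an irreducible component of $X_{P_0}$ which meets $X^\circ_{P_0}$. Proposition~\ref{prp:component} applies. So $W_0$ is a normal connected component of $X_{P_0}$, and the volume form of $K_2(A)$ generates $\omega_{W_0}$.

We relate $\kappa$ to $\cE$. The morphism $K_2(B)\to|L|$ which sends $\{a,b,c\}$ to the divisor of $\theta_a\theta_b\theta_c$ pulls $\cO(1)$ back to $\cL$. It gives a nonzero map $V\to H^0(\cL)=H^0(\cE)$ with $H$-invariant kernel. By irreducibility and \eqref{eq:nine}, this map is an isomorphism. The four preimages under $\rho$ of a general $Z$ correspond to the four sections in \eqref{eq:sj}. Hence the evaluation map $V\to\cE(Z)$ is $(s_0,\dots,s_3)$. It is surjective, with kernel $\kappa(Z)$.

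Thus $\kappa$, followed by the Pl\"ucker embedding, is given by the image of $\bw4V\to H^0(\det\cE)$. By Lemma~\ref{lmm:ample}, this linear system has no fixed divisor. Let $p\colon T\to K_2(A)$ and $r\colon T\to W_0$ resolve $\kappa$, with $T$ smooth. Then
\[
p^*h_0=r^*\cO(1)+E,
\]
where $E$ is effective and $p$-exceptional. The volume form vanishes along every $p$-exceptional divisor, and it generates $\omega_{W_0}$. So $E$ is also $r$-exceptional. It follows that
\[
H^0(K_2(A),kh_0)=H^0(W_0,\cO(k))\quad\text{for all }k\ge0 .
\]
Both line bundles are ample, so $\kappa$ is an isomorphism. This proves item (1). The bundles $\cE$ and $\kappa^*\cF$ are the same quotient of $V\otimes\cO$ outside a subset of codimension at least $2$. They are therefore isomorphic, and item (2) follows.

Let $\omega\in\gc$ vanish on every $U\in W_0$. For general $x,z\in B$, the points $x,x+\varepsilon,z$ lie in some $\Sigma$. Hence $\omega$ vanishes on $\{y=x+\varepsilon\}\subset B^3$. The restriction of $\omega_k$ to this subvariety is
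\[
\vartheta_1(2x+z+\varepsilon)\,\vartheta_k(\varepsilon)\,\vartheta_k(x-z+\varepsilon)\,\vartheta_k(z-x).
\]
For $k=3,4$ these sections are nonzero by \eqref{eq:eps}. They have different divisors, because $\Theta_3$ passes through $0$ and is therefore equal to neither $\Theta_4+\varepsilon$ nor $\Theta_4$. So restriction to $\{y=x+\varepsilon\}$ has rank at least $2$ on $\gc$, and its kernel is $P_0$. This proves item (3).\qed

\section{The general pencil}\label{sec:general}

\subsection{Main result}
By Propositions~\ref{prp:local}(1) and~\ref{prp:special}, the family of schemes $X_P$ over $\Gr(2,\gc)$ is smooth along $W_0$. Hence there is a ball $\DD\subset\Gr(2,\gc)$ around $P_0$ over which $W_0$ extends to a smooth projective family of connected components $W_P\subset X_P$. Each $(W_P,h)$ is a deformation of $(K_2(A),h_0)$, so it defines a point of $\Kum^2_{10}$.

Shrink $\DD$ so that \eqref{eq:no6} holds on it. By Theorem~\ref{thm:OG}(1), Proposition~\ref{prp:special} and semicontinuity, we may also assume the following for $P\in\DD$.
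\begin{enumerate}
\item[(a)] On $W_P$ the bundle $\cF$ is simple, $H^1(\End\cF)=0$ and $H^0(\cF)=V$.
\item[(b)] The group $\ov H$ preserves $W_P$ and acts trivially on $H^2(W_P)$.
\item[(c)] An element of $\gc$ which vanishes on every $U\in W_P$ belongs to $P$.
\end{enumerate}

\begin{prp}\label{prp:connected}
If $P\in\DD$ is general, then $X_P=W_P$.
\end{prp}

\subsection{Chern classes}

\begin{lmm}\label{lmm:chern}
For $P\in\DD$ we have $c_2(W_P)=8c_2(\cF)-3h^2$ in $\CH^2(W_P)$, and $\int_{W_P}c_4(\cF)=9$.
\end{lmm}
\begin{proof}
By \eqref{eq:tangent}, the tangent bundle of $W_P$ is the restriction of the class
\[
\mathsf T=\cU^\vee\otimes\cF-2\,\bw3\cU^\vee+\cF^\vee(1)\in K_0(\Gr(5,V)).
\]
Write $p_k(\cdot)=k!\,\ch_k(\cdot)$ and $p_k=p_k(\cF)$. Then $p_1=h$ and $p_k(\cU^\vee)=(-1)^{k+1}p_k$. Using $\bw3\cU^\vee=(\bw2\cU)(1)$, one finds the following values.
\[
\begin{array}{c|c|c|c}
& k=2& k=3& k=4\\ \hline
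\cU^\vee\otimes\cF&2h^2+p_2&9p_3&8hp_3-6p_2^2+p_4\\
\bw3\cU^\vee&3h^2-3p_2&h^3-6hp_2-p_3&-6h^2p_2+3p_2^2+3p_4\\
\cF^\vee(1)&2h^2+p_2&h^3+3hp_2-p_3&6h^2p_2-4hp_3+p_4\\ \hline
\mathsf T&8p_2-2h^2&10p_3+15hp_2-h^3&18h^2p_2+4hp_3-12p_2^2-4p_4
\end{array}
\]
We have $c_1(\mathsf T)=0$ and $p_2=h^2-2c_2(\cF)$. The first column therefore gives $c_2(\mathsf T)=8c_2(\cF)-3h^2$ in the torsion-free Chow ring of the Grassmannian. Restricting to $W_P$ proves the first assertion.

On $W_P$ we have $p_2=(h^2-c_2(W_P))/4$. By \eqref{eq:numbers} and $q(h)=10$, the intersection numbers are
\[
h^4=900,\qquad h^2p_2=90,\qquad p_2^2=36 .
\]
Moreover $p_3(\mathsf T)=0$ in rational cohomology, and $p_4(\mathsf T)=2\cdot756-4\cdot108=1080$. The last two columns give $hp_3=-45$ and $p_4=-18$. By Newton's identities,
\[
\int_{W_P}c_4(\cF)=\frac{h^4-6h^2p_2+3p_2^2+8hp_3-6p_4}{24}=\frac{216}{24}=9 .\qedhere
\]
\end{proof}

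\subsection{Isotropic subspaces through a given vector}
Let $V'\subset V$ be a hyperplane, and let $\cS$ be the tautological subbundle on the $16$-dimensional Grassmannian $\Gr(4,V')$. The bundle
\[
\cG:=\bw2\cS^\vee\oplus\bw2\cS^\vee\oplus\bw3\cS^\vee
\]
is globally generated, of rank $16$.

\begin{lmm}\label{lmm:through}
Let $P=\langle\omega_1,\omega_2\rangle$ be a commuting pencil. Let $x\in V\setminus V'$ be such that $\iota_x\omega_1$ has rank $8$. Then $\CC x\oplus S$ belongs to $X_P$ if and only if $S\in\Gr(4,V')$ is a zero of the section
\[
\sigma_x:=(\iota_x\omega_1,\ \iota_x\omega_2,\ \omega_1)_{|\cS}\in H^0(\cG).
\]
\end{lmm}
\begin{proof}
We must show that $\sigma_x(S)=0$ implies $\omega_{2|S}=0$. Contract $\omega_1\wedge\omega_2=0$ with $x$ and then with $v\in V'$, and restrict to $S$. Only one term survives, and we get
\[
(\iota_v\iota_x\omega_1)_{|S}\wedge\omega_{2|S}=0 .
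\]
The form $\iota_x\omega_1$ is nondegenerate on $V'$, so the first factor ranges over all of $S^\vee$. Since $\dim S=4$, it follows that $\omega_{2|S}=0$.
\end{proof}

\begin{lmm}\label{lmm:atmost}
The zero set of any section $\sigma$ of $\cG$ has at most $9$ connected components. If $O$ is a neighborhood of one of them in the classical topology, then every section close enough to $\sigma$ has a zero in $O$.
\end{lmm}
\begin{proof}
A general pair of alternating $2$-forms on $V'$ splits $V'$ into four planes which are orthogonal for both forms. The common Lagrangian subspaces are the sums of four lines, one in each plane. So a general section of the first two summands of $\cG$ vanishes on $(\PP^1)^4$. There $\bw3\cS^\vee$ is a sum of line bundles of classes $\sum_{i\ne j}e_i$, where $e_1,\dots,e_4$ are the pull-backs of the point classes. Hence
\[
\int c_{16}(\cG)=\int_{(\PP^1)^4}\ \prod_{j=1}^4\sum_{i\ne j}e_i=9,
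\]
the number of derangements of four letters.

The variety $I=\{(\sigma,S)\mid\sigma(S)=0\}$ is a vector bundle over $\Gr(4,V')$, so it is smooth and irreducible. The projection $I\to H^0(\cG)$ is proper and generically finite of degree $9$. Let $I\to I'\to H^0(\cG)$ be its Stein factorization. The second map is finite of degree $9$, from an irreducible variety onto a smooth one. It is therefore open, and its fibers have at most $9$ points. Both assertions follow.
\end{proof}

We need to know that every isotropic subspace contains a vector to which Lemma~\ref{lmm:through} applies.

\begin{lmm}\label{lmm:rank8}
Let $\omega\in\gc$ be general. Every $5$-dimensional subspace $U$ which is isotropic for $\omega$ contains a vector $x$ such that $\iota_x\omega$ has rank $8$.
\end{lmm}
\begin{proof}
Since $\SL(V)\cdot\gc$ is dense, it suffices to prove this for general $\omega\in\bw3V^\vee$. For isotropic $U$, define
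\[
\psi\colon V/U\longrightarrow\bw2U^\vee,\qquad\psi(v)=(\iota_v\omega)_{|U}.
\]
By Lemma~\ref{lmm:stable}, a general $\omega$ has no isotropic subspace of dimension $6$, so $\psi$ is injective. For $0\neq x\in U$, the form $\iota_x\omega$ has rank $8$ if and only if it pairs $U/\CC x$ perfectly with $V/U$. This means that $x\notin\ker\psi(v)$ for every $v\ne0$.

Call an injective linear map $\psi\colon V/U\to\bw2U^\vee$ \emph{bad} if the kernels of the forms $\psi(v)$, for $v\ne0$, cover $U$. We claim that the bad maps have codimension at least $11$ in the $40$-dimensional space of all linear maps.

Let $\Pi\cong\PP^3$ be the projectivized image of a bad map, and let $\Gamma=\Pi\cap\Gr(2,U^\vee)$ be the locus of forms of rank $2$. The kernels of the forms of rank $4$ sweep out a subset of $\PP(U)=\PP^4$ of dimension at most $3$. The kernel of a form of rank $2$ is a plane in $\PP(U)$. Hence $\dim\Gamma\ge2$. Now $\Gamma$ is cut out by the five quadrics $\alpha\wedge\alpha=0$, so it either contains a plane or is an irreducible quadric.

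The planes in $\Gr(2,5)$ form two families, of dimensions $6$ and $7$. In the first case $\psi$ therefore depends on at most $7+6+16=29$ parameters: the plane, the space $\Pi\subset\PP^9$ containing it, and a basis of the image. In the second case the five quadrics are proportional. Then all the forms in $\Pi$ have a common kernel vector, and $\psi$ depends on at most $4+24=28$ parameters. This proves the claim.

For fixed $U$, the trivectors vanishing on $U$ form a space of dimension $74$, and $\omega\mapsto\psi$ is a linear surjection. So the pairs $(U,\omega)$ with $\psi$ bad form a set of dimension at most $20+74-11=83$. It cannot dominate $\bw3V^\vee$, which has dimension $84$.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:connected}}
A general $P\in\DD$ has a basis $\omega_1,\omega_2$ such that the conclusion of Lemma~\ref{lmm:rank8} holds for $\omega_1$. Suppose that there is a point $U\in X_P\setminus W_P$. Choose $x\in U$ such that $\iota_x\omega_1$ has rank $8$, and a hyperplane $V'$ not containing $x$.

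By Lemma~\ref{lmm:through}, for $y$ close to $x$ the zero set of $\sigma_y$ is identified with $\{U'\in X_P\mid y\in U'\}$. The subset $W_P$ is open and closed in $X_P$. So the connected component of the zero set of $\sigma_x$ which contains $U$ is compact and disjoint from $W_P$. By the second assertion of Lemma~\ref{lmm:atmost}, every $y$ close enough to $x$ lies in some $U'\in X_P\setminus W_P$.

On the other hand, a general $y\in V$ is a general section of the globally generated bundle $\cF$ on $W_P$. By Lemma~\ref{lmm:chern} it has exactly $9$ zeros, i.e., it lies in exactly $9$ subspaces belonging to $W_P$. So for general $y$ close to $x$, the zero set of $\sigma_y$ has at least $10$ connected components. This contradicts Lemma~\ref{lmm:atmost}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Recovering the pencil}
By Proposition~\ref{prp:connected}, $X_P$ is smooth and connected of dimension $4$ for $P$ in a Zariski dense subset of $\Gr(2,\gc)$. This is a constructible condition. So there is a dense Zariski open subset $G^\circ\subset\Gr(2,\gc)$ over which the $X_P$ form a smooth family of connected fourfolds. They are deformations of $(K_2(A),h_0)$, and this proves item (1) of Theorem~\ref{thm:main}. We obtain a morphism
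\[
m\colon G^\circ\longrightarrow\Kum^2_{10}.
\]
After shrinking $G^\circ$, we may assume that \eqref{eq:no6} and properties (a)--(c) of Section~\ref{sec:general} hold for every $P\in G^\circ$, with $W_P=X_P$. Then Lemma~\ref{lmm:chern} holds for these pencils as well.

\begin{lmm}\label{lmm:recover}
Let $P,P'\in G^\circ$. If there is an isomorphism $\phi\colon X_P\to X_{P'}$ with $\phi^*\cF\cong\cF$, then $P'$ belongs to the $\PSp_4(\FF_3)$-orbit of $P$.
\end{lmm}
\begin{proof}
Both fourfolds are embedded by the full space of sections of $\cF$. So $\phi$ is the restriction of some $g\in\PGL(V)$.

An element of $\mathrm{GL}(V)$ acting trivially on $X_{P}$ induces an automorphism of $\cF$, and hence it is a scalar by (a). The same holds for $X_{P'}$. By (b), $\ov H$ is therefore a subgroup of order $81$ of $\Aut^0(X_P)$, and also of $\Aut^0(X_{P'})$. A group of order $162$ has only one such subgroup. Thus conjugation by $\phi$ carries $\ov H$ to $\ov H$, and consequently $g\in N$. In particular $g$ preserves $\PP(\gc)$, and (c) gives $gP=P'$.
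\end{proof}

\subsection{Local completeness}
We claim that $m$ is quasi-finite. Otherwise there is a nonconstant holomorphic arc $P_t$ in $G^\circ$ such that all the $X_{P_t}$ are isomorphic. By the Fischer--Grauert theorem, this family is locally trivial. The restrictions of $\cF$ then form a family of bundles on a fixed fourfold. Since $H^1(\End\cF)=0$, they are all isomorphic for small $t$. By Lemma~\ref{lmm:recover}, these $P_t$ belong to one finite orbit, which is absurd.

The varieties $G^\circ$ and $\Kum^2_{10}$ are irreducible of dimension $4$. Hence $m$ is dominant.

\subsection{Stability}
For very general $P$ we now have $\Pic(X_P)=\ZZ h$. Let $\cF\to\mathscr Q$ be a torsion-free quotient of rank $r$, with $0<r<4$. It is globally generated, so $c_1(\mathscr Q)=kh$ with $k\ge0$.

If $k=0$, then $r$ general sections give an isomorphism $\cO^{\oplus r}\cong\mathscr Q^{\vee\vee}$. We get a nonzero map $\cF\to\cO$. Composing it with a nonzero section of $\cF$ gives an endomorphism of rank $1$, which contradicts (a). So $k\ge1$, and $k/r>1/4$.

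Thus $\cF$ is slope stable for very general $P$, and by openness of stability it is so for general $P$. Item (2) of Theorem~\ref{thm:main} follows from Lemma~\ref{lmm:chern} and Theorem~\ref{thm:OG}(2).

\subsection{Birationality}
Pencils in the same $N$-orbit give projectively equivalent fourfolds. Conversely, let $P,P'\in G^\circ$ lie over the same general point of $\Kum^2_{10}$, and let $\phi\colon X_P\to X_{P'}$ be an isomorphism of polarized varieties. Both restrictions of $\cF$ are slope stable, so $\phi^*\cF\cong\cF$ by Theorem~\ref{thm:OG}(2). By Lemma~\ref{lmm:recover}, $P$ and $P'$ are in the same orbit. Hence the general fiber of $m$ is a single $\PSp_4(\FF_3)$-orbit. This proves item (3).\qed

\subsection{Proof of Corollary~\ref{crl:main}}
The rational variety $\Gr(2,\gc)$ dominates $\Kum^2_{10}$. The basis \eqref{eq:cartan} is defined over $\QQ$, so the pencils defined over $\QQ$ are Zariski dense, and they give fourfolds defined over $\QQ$. A general $(M,h)$ is isomorphic to some $X_P$ with its Pl\"ucker polarization, and O'Grady's bundle is the restriction of $\cF$. So $h$ is very ample and the bundle is globally generated. Equality \eqref{eq:chow} is the first assertion of Lemma~\ref{lmm:chern}.\qed

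\begin{thebibliography}{SGA2}

\bibitem[BD]{BD} A.~Beauville and R.~Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension~4}, C.~R.~Acad.\ Sci.\ Paris \textbf{301} (1985), 703--706.

\bibitem[BMT]{BMT} V.~Benedetti, L.~Manivel and F.~Tanturri, \emph{The geometry of the Coble cubic and orbital degeneracy loci}, Math.\ Ann.\ \textbf{379} (2021).

\bibitem[BL]{BL} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[BNS]{BNS} S.~Boissi\`ere, M.~Nieper-Wi\ss kirchen and A.~Sarti, \emph{Higher dimensional Enriques varieties and automorphisms of generalized Kummer varieties}, J.~Math.\ Pures Appl.\ \textbf{95} (2011), 553--563.

\bibitem[DV]{DV} O.~Debarre and C.~Voisin, \emph{Hyper-K\"ahler fourfolds and Grassmann geometry}, J.~reine angew.\ Math.\ \textbf{649} (2010), 63--87.

\bibitem[GRS]{GRS} F.~Giovenzana, A.~Rojas and J.~Song, \emph{A locally complete family of Kummer type hyperk\"ahler fourfolds}, arXiv:2611.16593.

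\bibitem[GSW]{GSW} L.~Gruson, S.~V~Sam and J.~Weyman, \emph{Moduli of abelian varieties, Vinberg $\theta$-groups, and free resolutions}, in: Commutative Algebra, Springer, 2013, 419--469.

\bibitem[HT]{HT} B.~Hassett and Yu.~Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc.\ Math.\ J.\ \textbf{13} (2013), 33--56.

\bibitem[Kap]{Kap} I.~Kaplansky, \emph{Commutative rings}, revised ed., University of Chicago Press, 1974.

\bibitem[Kem]{Kem} G.~Kempf, \emph{Instability in invariant theory}, Ann.\ of Math.\ \textbf{108} (1978), 299--316.

\bibitem[Muk]{Muk} S.~Mukai, \emph{Curves, $K3$ surfaces and Fano $3$-folds of genus $\le10$}, in: Algebraic Geometry and Commutative Algebra, Vol.~I, Kinokuniya, 1988, 357--377.

\bibitem[OG]{OG} K.~G.~O'Grady, \emph{Rigid stable rank 4 vector bundles on HK fourfolds of Kummer type}, \'Epijournal G\'eom.\ Alg\'ebrique, special volume in honour of C.~Voisin (2024), Article~19; arXiv:2203.03987.

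\bibitem[Per]{Per} L.~Pertusi, \emph{Noncommutative varieties and stability conditions: an overview}, arXiv:2602.24016.

\bibitem[RS]{RS} E.~M.~Rains and S.~V~Sam, \emph{Invariant theory of $\bigwedge^3(9)$ and genus-2 curves}, Algebra Number Theory \textbf{12} (2018), 935--957.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[VE]{VE} \`E.~B.~Vinberg and A.~G.~Elashvili, \emph{A classification of the three-vectors of nine-dimensional space}, Trudy Sem.\ Vektor.\ Tenzor.\ Anal.\ \textbf{18} (1978), 197--233.

\bibitem[Yos]{Yos} K.~Yoshioka, \emph{Bridgeland's stability and the positive cone of the moduli spaces of stable objects on an abelian surface}, Adv.\ Stud.\ Pure Math.\ \textbf{69} (2016), 473--537.

\end{thebibliography}

\end{document}
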